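\documentclass[12pt]{amsart}
\usepackage{mathtools,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem*{previousresult}{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\OO}{\mathbf{O}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{Polynomial Integrals and Killing Scales on Flat Tori}
\author{Claude}
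\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all first integrals, polynomial in the momenta, of a particle in a smooth real potential on a flat torus. In every dimension and every degree, they are generated by the conserved linear momenta and the energies of the orthogonally separated parts of the potential. In dimension two this proves the conjecture that such integrals reduce to integrals of degree at most two, which was known in low degrees and for trigonometric polynomials. The result follows from a classification of the Killing tensors of all metrics conformal to a flat torus of dimension at least three. We regard the metric as a Killing scale for a constant conformal Killing tensor, and apply a reflection criterion for Killing scales in the complex domain, where a single direction dominates the potential.
\end{abstract}
\maketitle

\section{Introduction}

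Let $T=\R^n/\Lambda$ be a flat torus with metric $g_0$, and let $V$ be a smooth real function on $T$. A \textit{polynomial integral} of the Hamiltonian
\[
	H=\tfrac12|p|^2+V(x)
\]
is a function $F$ on $T^*T$, polynomial in $p$ with smooth coefficients, such that
\[
	\cL F=0,\qquad \text{where}\quad \cL=p\cdot\partial_x-\nabla V\cdot\partial_p .
\]

Some integrals can be read off from the Fourier series $V=\sum_{m\in\Lambda^*}\hat V_me^{im\cdot x}$. The \textit{spectrum} of $V$ is $\cS=\{m\neq0:\hat V_m\neq0\}$. Join two points of $\cS$ when they are not orthogonal. The connected components of this graph span mutually orthogonal subspaces $E_1,\dots,E_h$, which we call the \textit{blocks} of $V$. Let $E_0$ be the orthogonal complement of their sum, let $p_i$ be the component of $p$ in $E_i$, and let $V_i$ be the part of the Fourier series with frequencies in $\cS\cap E_i$. The components of $p_0$ are integrals, and so are the \textit{partial energies}
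\[
	H_i=\tfrac12|p_i|^2+V_i,\qquad 1\le i\le h .
\]
The problem is whether there are any others. For trigonometric polynomials, complete integrability was decided by Kozlov and Treshch\"ev.

\begin{previousresult}[\cite{KT}]
Let $V$ be a real trigonometric polynomial. Then $H$ has $n$ independent polynomial integrals if and only if $\cS$ lies on at most $n$ mutually orthogonal lines through the origin.
\end{previousresult}

For general potentials, progress has been made one degree at a time, and on the two-torus. There the expected answer is recorded as a conjecture, communicated by Bialy, in the problem list \cite[\S3.1.1]{BMMT}. It says that for non-constant $V$, an integral of odd degree forces a linear integral, and a non-trivial integral of even degree forces a non-trivial quadratic one. Degrees three and four are treated in \cite{Bialy,DK,AA}, and degree five for analytic $V$ in \cite{Mironov}. Further results in higher degree are in \cite{DKT}, and the case of trigonometric polynomials is covered by \cite{KD}. To our knowledge the conjecture has remained open in general.

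We solve the problem with no restriction on the degree, the dimension or the number of integrals.

\begin{theoremA}[Theorem \ref{Thm:Natural}]\label{Thm:A}
Let $V$ be a smooth real function on a flat torus of any dimension. Every polynomial integral of $H$ is a polynomial in $H_1,\dots,H_h$ and the components of $p_0$.
\end{theoremA}

\begin{theoremA}[Corollary \ref{Cor:Conj}]\label{Thm:B}
The theorem of Kozlov and Treshch\"ev holds for all smooth real potentials. On a flat two-torus with $V$ non-constant, an integral of odd degree exists only if a linear integral exists. An integral which is not a polynomial in $H$ exists only if a quadratic one with this property exists.
\end{theoremA}

These results follow from a theorem in conformal geometry. A \textit{Killing tensor} of a metric $g$ is an integral of its geodesic flow which is a homogeneous polynomial in $p$. Its trace-free part is a conformal Killing tensor $\Phi$. Following Goodwin, Gover and Leistner \cite{GGL}, we say that $g$ is a \textit{Killing scale} for $\Phi$. On a flat torus the conformal Killing tensors are the constant trace-free tensors, that is, the homogeneous harmonic polynomials $\Phi(p)$. We find all of their Killing scales.

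\begin{theoremA}[Theorem \ref{Thm:Killing}]\label{Thm:C}
Let $n\ge3$ and let $g=\lambda g_0$, where $\lambda$ is a smooth positive function on $T$. Let $E_1,\dots,E_h$ be the blocks of $\lambda$, and $\lambda_1,\dots,\lambda_h$ the corresponding parts of its Fourier series. The algebra of Killing tensors of $g$ is generated by
\[
	H_g=|p|^2/\lambda,\qquad K_i=|p_i|^2-\lambda_iH_g\quad(1\le i\le h),
\]
and the components of $p_0$. The metric $g$ is a Killing scale for $\Phi$ if and only if $\Phi$ is invariant under $O(E_1)\times\dots\times O(E_h)$.
\end{theoremA}

For $\lambda$ depending on one variable, this is a theorem of Heil, Moroianu and Semmelmann \cite{HMS}. We make no claim about the analogue of Theorem \ref{Thm:C} for $n=2$, which is the problem of Bolsinov, Kozlov and Fomenko \cite{BKF}. Theorem \ref{Thm:A} does include $n=2$, because an integral defined at all energies can be studied on one energy level in a higher dimension.

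Our proof uses a reflection criterion which resembles that of \cite[Lemma 6.6 and Theorem 6.8]{GGL}. There the prolongation of $\Phi$ is decomposed under the reflection in a non-null parallel scale tractor, and the corresponding Einstein metric is a Killing scale exactly when the odd part vanishes. For the hyperbolic metric $t^{-2}g_0$, where $t=\nu\cdot x$, the criterion says that $\Phi$ is even under reflection in $\nu$. A smooth periodic scale does not look like this on the real torus. However, it does look like a function of one variable near the complex hyperplane on which it first becomes singular, or large. We prove our criterion for all scales of one variable, and apply it there to $\Phi$ and to the next term of the integral. The resulting symmetry of $V$ is incompatible with $V$ being real, unless $V$ separates.

Several other ingredients have a history. The two resonance conditions in Section \ref{Sec:Spec} come from Poincar\'e's perturbation method and are standard in this subject \cite{KT,DK}. Feldman, Kn\"orrer and Trubowitz \cite{FKT} used a quantum form of them to show that real finite-gap periodic potentials in the plane separate. Symmetry of a potential about its polar hyperplanes is familiar from quantum Calogero--Moser operators \cite{CFV,Taniguchi}. Pairing a dominant frequency with one at an acute angle to it, as we do in Section \ref{Sec:Entire}, is modelled on \cite{KT}.

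The paper is organised as follows. Section \ref{Sec:Prelim} sets up the equations and proves the reflection criterion. In Section \ref{Sec:Spec} we show that a counterexample would be a finite sum of analytic functions of one variable, which either are entire or have a pole as their nearest singularity. We exclude poles in Section \ref{Sec:Poles} and entire functions in Section \ref{Sec:Entire}. The main theorems are deduced in Section \ref{Sec:Class}, and Section \ref{Sec:Ex} gives examples.

\section{Killing Tensors on Conformally Flat Tori}\label{Sec:Prelim}

Until the end of Section \ref{Sec:Entire} we assume that $n\ge3$ and $V<0$. Dot products are extended complex bilinearly, and $|p|^2$ means $p\cdot p$ also for complex $p$. The letters $C$ and $c$ denote positive constants which may change from line to line.

\subsection{Integrals on an Energy Level}

The hypersurface $\Sigma=\{H=0\}$ is the unit cosphere bundle of $g=-2Vg_0$, and on it $\cL$ is proportional to the geodesic vector field. A polynomial in $p$ vanishes on $\Sigma$ if and only if it is a multiple of $H$. An \textit{integral on $\Sigma$} is a real polynomial $F$, taken modulo $H$, with $\cL F=0$ on $\Sigma$. Its \textit{degree} $d$ is the least degree of a representative.

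The even and odd parts of an integral are again integrals. We therefore assume that
\[
	F=F^{(d)}+F^{(d-2)}+\cdots,
\]
where a superscript in brackets denotes the homogeneous part of that degree in the momenta.

Let $\cH=\bigoplus_j\cH_j=\C[p]/(|p|^2)$. Each class in $\cH_j$ has a unique harmonic representative, so $\cH_j$ is the space of trace-free symmetric tensors of rank $j$. The \textit{conformal Killing operator} is
\[
	\sD=p\cdot\partial_x\colon C^\infty(T)\otimes\cH_j\to C^\infty(T)\otimes\cH_{j+1}.
\]

\begin{lemma}\label{Lem:D}
Let $f\in C^\infty(T)\otimes\cH_j$.
\begin{enumerate}
\item[(a)] We have $|m|\,|\hat f_m|\le C\,|\widehat{(\sD f)}_m|$ for all $m\in\Lambda^*$. In particular, $\sD f=0$ only if $f$ is constant.
\item[(b)] For each $\nu\in\R^n$ there are an integer $N$ and a differential operator $\Theta$ with constant coefficients, both independent of $f$, such that $(\nu\cdot\partial_x)^Nf=\Theta\sD f$.
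\end{enumerate}
\end{lemma}

\begin{proof}
Since $n\ge3$, the ring $\cH$ is a domain. So multiplication by $m\cdot p$ is injective for every complex $m\ne0$. Compactness of the real unit sphere gives (a). The maximal minors of this multiplication map have no common zero except $m=0$. By the Nullstellensatz, some power of $\nu\cdot m$ lies in the ideal they generate, and Cramer's rule gives (b).
\end{proof}

The class of $F^{(d)}$ in $C^\infty(T)\otimes\cH_d$ is annihilated by $\sD$, so it is constant. Its harmonic representative $\Phi(p)$ is the \textit{symbol} of $F$.

\subsection{Decomposition Along a Direction}\label{Sec:Split}

Let $\nu$ be a unit vector parallel to an element of $\Lambda^*$. Write
\[
	x=t\nu+s,\qquad p=\rho\nu+q,\qquad s,q\in\nu^\perp .
\]
The projection of $\Lambda^*$ to $\nu^\perp$ is a lattice, and every function on $T$ has an expansion $f=\sum_bf_{[b]}(t)e^{ib\cdot s}$ over this lattice. Put
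\[
	v=V_{[0]},\qquad U=V-v,\qquad \cY=q\cdot\partial_s-\partial_sU\cdot\partial_q .
\]
On $\Sigma$ we have $\rho^2=-|q|^2-2V$. Hence $F$ has a unique representative
\[
	F=A+\rho B,
\]
where $A$ and $B$ are polynomials in $q$, of degrees at most $d$ and $d-1$. These are the even and odd parts of $F$ under reflection in $\nu$. The equation $\cL F=0$ is equivalent to the pair
\begin{align}
	\cE_1(A,B)&:=\partial_tA+\cY B=0,\label{Eqn:E1}\\
	\cE_2(A,B)&:=\cY A-(|q|^2+2V)\partial_tB-V_tB=0.\label{Eqn:E2}
\end{align}
The leading part $A^{(d)}+\rho B^{(d-1)}$ is constant and represents $\Phi$. The lower parts satisfy
\begin{equation}\label{Eqn:Rec}
	\sD\bigl(A^{(j)}+\rho B^{(j-1)}\bigr)=\partial_sU\cdot\partial_q\bigl(A^{(j+2)}+\rho B^{(j+1)}\bigr)+(2V\partial_t+V_t)B^{(j+1)} .
\end{equation}

\subsection{The Reflection Criterion}

When nothing depends on $s$, equation \eqref{Eqn:E2} involves only the odd part.

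\begin{lemma}\label{Lem:Refl}
Let $v(t)$ be a non-constant function, either smooth on an interval or holomorphic on a domain. Let $B(t,q)$ be a polynomial in $q$ with coefficients of the same kind. If
\[
	(|q|^2+2v)\partial_tB+v'B=0,
\]
then $B=0$.
\end{lemma}

\begin{proof}
The polynomial $(|q|^2+2v)B^2$ is independent of $t$. It is therefore divisible by $|q|^2+2v_0$ for each of the infinitely many values $v_0$ of $v$, so it is zero.
\end{proof}

For $v=-\frac12t^{-2}$ the metric is hyperbolic, and the conclusion $B=0$ is the translation invariant case of the criterion in \cite{GGL}.

\section{The Spectrum of a Killing Scale}\label{Sec:Spec}

Let $F$ be an integral on $\Sigma$ of degree $d\ge1$. Choose a representative with $F^{(d)}=\Phi$ and $F^{(d-2)}$ harmonic. Then $\cL F=GH$ for a polynomial $G$ of degree at most $d-3$, and so
\begin{align}
	p\cdot\partial_xF^{(d-2)}-\nabla V\cdot\nabla\Phi&=\tfrac12|p|^2G^{(d-3)},\label{Eqn:First}\\
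	p\cdot\partial_xF^{(d-4)}-\nabla V\cdot\partial_pF^{(d-2)}&=\tfrac12|p|^2G^{(d-5)}+VG^{(d-3)} .\label{Eqn:Second}
\end{align}

\subsection{The First Resonance Condition}

Define
\[
	Z_\Phi=\{m\in\C^n: m\cdot\nabla\Phi\in(m\cdot p,\,|p|^2)\},
\]
where the brackets denote the ideal in $\C[p]$. This set depends only on the class of $\Phi$ in $\cH$. It is an algebraic cone, since multiplication by $m\cdot p$ on $\cH_{d-2}$ has constant rank for $m\neq0$. The Fourier coefficients of \eqref{Eqn:First} show that
\[
	\cS\subset Z_\Phi .
\]

\begin{lemma}\label{Lem:Curve}
Let $\Gamma\subset\mathbb{P}(Z_\Phi)$ be an irreducible algebraic curve with infinitely many real points, and let $W\subset\R^n$ be their span. Then $\Phi$ is invariant under $SO(W)$.
\end{lemma}

\begin{proof}
The curve $\Gamma$ is non-degenerate in $\mathbb{P}(W\otimes\C)$. We claim that for a generic null vector $p$, the hyperplane $p^\perp$ meets $\Gamma$ transversally in smooth points. If $W\ne\R^n$, the null cone projects onto $W\otimes\C$, and the claim is Bertini's theorem. If $W=\R^n$, the claim can fail only if the null quadric is the dual variety of $\Gamma$. By biduality $\Gamma$ would then be the null quadric, which has no real points.

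The $\deg\Gamma$ points of intersection span the hyperplane $p^\perp\cap(W\otimes\C)$. Otherwise some hyperplane would contain them and a further point of $\Gamma$, contradicting B\'ezout's theorem. Each of these points $m$ satisfies $m\cdot\nabla\Phi(p)=0$. So the components of $\nabla\Phi(p)$ and $p$ in $W\otimes\C$ are proportional. The derivatives of $\Phi$ along $\mathfrak{so}(W)$ thus vanish on the null cone. They are harmonic, so they are zero.
\end{proof}

\begin{proposition}\label{Prp:Lines}
Let $E$ be a block. Either $\Phi$ is invariant under $SO(E)$, or $Z_\Phi\cap E$ is a finite union of lines.
\end{proposition}

\begin{proof}
Suppose that $Z_\Phi\cap E$ contains infinitely many lines. Its projectivisation then contains an algebraic arc. By Lemma \ref{Lem:Curve}, $\Phi$ is $SO(W)$-invariant for some $W\subset E$ with $\dim W\ge2$. Take $W$ maximal with this property.

Suppose that $m=m'+m''\in Z_\Phi\cap E$, where $m'\in W$ and $m''\perp W$ are both non-zero. Choose a plane $W'\subset W$ containing $m'$. The $SO(W')$-orbit of $\R m$ is a real conic in $\mathbb{P}(Z_\Phi)$, and it spans $W'+\R m''$. By Lemma \ref{Lem:Curve}, $\Phi$ is invariant under $SO(W'+\R m'')$. Together with $SO(W)$, this group generates $SO(W+\R m'')$, contradicting maximality.

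Hence $\cS\cap E\subset W\cup W^\perp$. Since $\cS\cap E$ is connected and spans $E$, we have $W=E$.
\end{proof}

From here to the end of Section \ref{Sec:Entire} we make the following assumption, in order to derive a contradiction:
\begin{equation}\label{Eqn:Hyp}
	\text{$E$ is a block with $\dim E\ge2$, and $\Phi$ is not $SO(E)$-invariant.}\tag{$*$}
\end{equation}
By Proposition \ref{Prp:Lines}, $\cS\cap E$ lies on finitely many lines $\R\nu_1,\dots,\R\nu_J$. We take the $\nu_j$ to be unit vectors, and require each line to meet $\cS$. The part of $V$ belonging to $E$ is then
\[
	\sum_{j=1}^Jv_j(\nu_j\cdot x),\qquad v_j(t)=\sum_{a\neq0}\hat V_{a\nu_j}e^{iat}.
\]
Here $a$ runs over $\omega_j\Z$, where $\omega_j>0$ and $\omega_j\nu_j$ generates $\Lambda^*\cap\R\nu_j$.

\begin{lemma}\label{Lem:Oblique}
Let $\nu=\nu_j$, and use the notation of Section \ref{Sec:Split}.
\begin{enumerate}
\item[(a)] There is a frequency $\mu\nu+b\in\cS\cap E$ with $\mu\neq0$ and $0\ne b\in\nu^\perp$.
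\item[(b)] Suppose that $B^{(d-1)}=0$, and put $\varphi(q)=A^{(d)}$. Then $b\cdot\nabla\varphi\not\equiv0$ for all non-zero $b\in E\cap\nu^\perp$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because $\cS\cap E$ is connected and does not lie on a line. In (b), $\varphi$ represents $\Phi$. If $b\cdot\nabla\varphi\equiv0$, the plane spanned by $\nu$ and $b$ would lie in $Z_\Phi\cap E$.
\end{proof}

\subsection{The Second Resonance Condition}

\begin{lemma}\label{Lem:Second}
Let $m\in\Lambda^*\cap E$ with $m\notin Z_\Phi$. Then
\begin{equation}\label{Eqn:Res}
	\sum_{\substack{k,l\in\cS\\ k+l=m}}\frac{(k\cdot l)\,\hat V_k\hat V_l}{(k\cdot p)^2}=0
\end{equation}
for every null vector $p\in m^\perp\otimes\C$ at which the denominators are non-zero.
\end{lemma}

\begin{proof}
In each term, $k$ and $l$ lie in $E$ and neither is parallel to $m$. In particular the sum is finite. By \eqref{Eqn:First}, the coefficients of $F^{(d-2)}$ and $G^{(d-3)}$ at a frequency $k\neq0$ vanish unless $k\in\cS$. For $k\in\cS$ they are $\hat V_kQ_k$ and $-2i\hat V_kR_k$, where
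\begin{equation}\label{Eqn:QR}
	k\cdot\nabla\Phi=(k\cdot p)Q_k+|p|^2R_k .
\end{equation}
Take the coefficient of \eqref{Eqn:Second} at $m$, and evaluate it at a null vector $p$ with $m\cdot p=0$. Since $\hat V_m=0$, we obtain
\[
	\sum\hat V_k\hat V_l\,(l\cdot\nabla Q_k-2R_k)=0 .
\]
Differentiating \eqref{Eqn:QR} along $l$, and using $l\cdot p=-k\cdot p$, gives
\[
	l\cdot\nabla Q_k-2R_k=\frac{\nabla^2\Phi(k,l)}{k\cdot p}-\frac{(k\cdot l)(k\cdot\nabla\Phi)}{(k\cdot p)^2}.
\]
The first term is odd under exchange of $k$ and $l$. Symmetrising the second shows that the product of $m\cdot\nabla\Phi(p)$ with the sum in \eqref{Eqn:Res} is zero.

The null cone of $m^\perp\otimes\C$ is reduced. It is irreducible for $n\ge4$, and a pair of conjugate lines for $n=3$. As $\Phi$ is real and $m\notin Z_\Phi$, the function $m\cdot\nabla\Phi$ is non-zero on a dense subset of this cone. The result follows.
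\end{proof}

\subsection{Analytic Continuation}

\begin{proposition}\label{Prp:Cont}
The functions $v_j$ all extend holomorphically to a strip $|\im t|<r$. Let $r\in(0,\infty]$ be maximal. If $r<\infty$, then one of the $v_j$ is meromorphic in a wider strip, and has a pole $t_0$ with $|\im t_0|=r$.
\end{proposition}

\begin{proof}
\textit{Step 1: a convolution equation.} Fix $j$, put $\nu=\nu_j$, and choose $b$ as in Lemma \ref{Lem:Oblique}(a). Let
\[
	P_j(t)=\sum_\mu\mu\hat V_{\mu\nu+b}e^{i\mu t},\qquad
	w_j(t)=\sum_{a\ne0}a^{-1}\hat V_{a\nu}e^{iat},\qquad
	P_jw_j=\sum_ac_j(a)e^{iat}.
\]
The first sum is finite and not identically zero, and $v_j=-iw_j'$.

For large $|a|$, the vector $m=a\nu+b$ is not in $Z_\Phi$. The terms of \eqref{Eqn:Res} in which $k$ or $l$ lies on $\R\nu$ add up to $2c_j(a)/(\nu\cdot p)^2$.

In any other term, $k$ and $l$ lie on two distinct lines $\R\nu_{j'}$ and $\R\nu_{j''}$, with $j',j''\ne j$. For large $|a|$ this requires $\nu=y'\nu_{j'}+y''\nu_{j''}$ for some real $y',y''$. Then $k=ay'\nu_{j'}+O(1)$ and $l=ay''\nu_{j''}+O(1)$. Both $y'$ and $y''$ are non-zero, and $|y'|+|y''|>1$ by the strict triangle inequality.

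Fix a unit vector $e\in\nu^\perp$ which is not orthogonal to $b$ or to any $\nu_{j'}$ with $j'\ne j$. Take $p=e_1+ie_2$, where $e_1,e_2\in m^\perp$ are orthonormal and $e_1$ is the normalised projection of $e$. For large $|a|$ we have $\nu\cdot p\neq0$, and $|k\cdot p|\ge c|k|$ in the other terms. Hence there is $\delta_0>0$ such that, for large $|a|$,
\begin{equation}\label{Eqn:Conv}
	|c_j(a)|\le C\sum|\hat V_k||\hat V_l| ,
\end{equation}
where the sum is over at most $J^2$ pairs $k,l\in\cS\cap E$, each satisfying
\[
	|k|,|l|\ge\delta_0|a|,\qquad |k|+|l|\ge(1+\delta_0)|a| .
\]

\textit{Step 2: division by $P_j$.} For $0<\epsilon\le1$ and $L\ge1$, the weight $\varpi(a)=\min(e^{\epsilon|a|},L)$ is submultiplicative and non-decreasing in $|a|$. For $K\ge1$ put
\[
	|f|_K=\sup_a\,(1+|a|)^K\varpi(a)|\hat f(a)| .
\]
Up to a constant and an exponential, $P_j$ is a product of factors $e^{i\omega_jt}-z$.

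If $|z|\neq1$, the reciprocal of such a factor has exponentially decaying Fourier coefficients. So division by it is bounded for $|\cdot|_K$, uniformly in $L$ and in small $\epsilon$.

If $|z|=1$ and $f=(e^{i\omega_jt}-z)f_1$ with $f_1$ smooth, solve for the coefficients of $f_1$ starting from infinity. This gives $|\hat f_1(a)|\le\sum_{|a'|\ge|a|}|\hat f(a')|$, and so $|f_1|_K\le C|f|_{K+1}$.

It follows that there are $D$ and $\epsilon_0$ such that, for all $j$,
\begin{equation}\label{Eqn:Div}
	|v_j|_K\le C|P_jw_j|_{K+D},
\end{equation}
with $C$ independent of $L$ and of $\epsilon\le\epsilon_0$.

\textit{Step 3: analyticity.} Take $K=D+1$, let $R$ be large, and put $\epsilon=1/R$. Let $N_L=\max_j|v_j|_K$. This is finite and continuous in $L$, and $N_1$ does not depend on $R$. In \eqref{Eqn:Div}, estimate the frequencies $|a|\le R$ using the smoothness of $P_jw_j$ and $\varpi(a)\le e$. Estimate the others using \eqref{Eqn:Conv} and $\varpi(a)\le\varpi(|k|)\varpi(|l|)$. We obtain
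\[
	N_L\le C_0+C_0N_L^2/R,
\]
where $C_0\ge N_1$ is independent of $L$ and $R$. If $R>4C_0^2$, this excludes $N_L=2C_0$. By continuity, $N_L<2C_0$ for all $L$. Letting $L\to\infty$ shows that the coefficients of each $v_j$ decay exponentially.

\textit{Step 4: the nearest singularity.} Suppose that $r<\infty$, and choose $v_j$ which does not extend holomorphically to a wider strip. We have $|\hat V_k|=O(e^{-r'|k|})$ on $\cS\cap E$ for every $r'<r$. By \eqref{Eqn:Conv}, $P_jw_j$ is holomorphic for $|\im t|<(1+\delta_0)r$. So $w_j$ and $v_j$ are meromorphic there. Since $v_j$ is periodic, it has a pole on $|\im t|=r$.
\end{proof}

\section{Potentials with Poles}\label{Sec:Poles}

\begin{proposition}\label{Prp:Poles}
Under assumption \eqref{Eqn:Hyp}, the number $r$ of Proposition \ref{Prp:Cont} is not finite.
\end{proposition}

Suppose that $r<\infty$. Renumber so that $v_1$ has the pole $t_0$, and use the notation of Section \ref{Sec:Split} with $\nu=\nu_1$. Then $v=\hat V_0+v_1$. With $\tau=t-t_0$, we have
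\[
	v=\gamma\tau^{-k}+\cdots,\qquad \gamma\neq0,\quad k\ge1 .
\]
For $j\ne1$ we have $|\nu_j\cdot\nu|<1$, and the other blocks do not depend on $t$. So for real $s$, the function $U$ is holomorphic in $t$ on a strip strictly wider than $|\im t|<r$.

\subsection{Expansion at the Pole}

Let $\mathcal{R}$ be the ring of finite sums of terms $\tau^{a}(\log\tau)^lf(\tau,s)$. Here $a\in\Z$ and $l\ge0$, and $f$ is smooth, periodic in the real variable $s$, and holomorphic in $\tau$ on a small disc. We regard these as functions on the half of the disc where $|\im t|<r$. The ring $\mathcal{R}$ is closed under differentiation, and under integration in $\tau$ with initial values that are smooth and periodic in $s$.

Apply Lemma \ref{Lem:D}(b) to \eqref{Eqn:Rec}, and use downward induction on the degree. This shows that $A$ and $B$ extend holomorphically in $t$ to $|\im t|<r$, and that near $t_0$ they lie in $\mathcal{R}[q]$. Equations \eqref{Eqn:E1} and \eqref{Eqn:E2} continue to hold.

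Expand elements of $\mathcal{R}[q]$ in terms $f(s)\tau^a(\log\tau)^lq^I$, and give such a term the \textit{weight} $k|I|-2a$. Write $\operatorname{wt}$ for the largest weight that occurs. Then $\partial_t$ raises weights by $2$, and $\cY$ raises them by at most $k$.

\begin{lemma}\label{Lem:Weight}
Let $A',B'\in\mathcal{R}[q]$ with $\deg A'\le e$. Suppose that
\[
	\operatorname{wt}\cE_1(A',B')<ke+2,\qquad \operatorname{wt}\cE_2(A',B')<ke+k+2 .
\]
Then $\operatorname{wt}A'\le ke$ and $\operatorname{wt}B'<k(e-1)$.
\end{lemma}

\begin{proof}
Let $w=\max(\operatorname{wt}A',\operatorname{wt}B'+k)$. We may assume that $w\ge ke$. Let $A^*$ and $B^*$ be the parts of $A'$ and $B'$ of weights $w$ and $w-k$. The part of $\cE_1$ of weight $w+2$ and the part of $\cE_2$ of weight $w+k+2$ vanish. This gives
\[
	\partial_\tau A^*=0,\qquad (|q|^2+2\gamma\tau^{-k})\partial_\tau B^*+(\gamma\tau^{-k})'B^*=0 .
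\]
By Lemma \ref{Lem:Refl}, $B^*=0$. So $A^*$ is non-zero and independent of $\tau$, and it has degree $w/k$ in $q$. Hence $w=ke$, and both claims follow.
\end{proof}

\subsection{Symmetry of the Potential}

\begin{proof}[Proof of Proposition \ref{Prp:Poles}]
Lemma \ref{Lem:Weight} with $e=d$ gives $\operatorname{wt}A\le kd$ and $\operatorname{wt}B<k(d-1)$. In particular $B^{(d-1)}=0$. Put $\varphi(q)=A^{(d)}$.

Let a dot denote differentiation in $s$ along a fixed direction. Then $\deg\dot A\le d-2$. Differentiating \eqref{Eqn:E1} and \eqref{Eqn:E2} gives
\[
	\cE_1(\dot A,\dot B)=\partial_s\dot U\cdot\partial_qB,\qquad
	\cE_2(\dot A,\dot B)=\partial_s\dot U\cdot\partial_qA+2\dot U\partial_tB+\dot U_tB .
\]
Since $\operatorname{wt}U\le0$, the right hand sides have weights less than $k(d-2)$ and $k(d-1)+2$ respectively. Lemma \ref{Lem:Weight} with $e=d-2$ gives $\operatorname{wt}\dot B<k(d-3)$. So $\dot B^{(d-3)}$ involves only positive powers of $\tau$. Therefore
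\begin{equation}\label{Eqn:Bwall}
	B^{(d-3)}_{[b]}(t)\to0\quad\text{as }t\to t_0,\qquad\text{for every }b\neq0 .
\end{equation}

We now compute this function. For $j=d-2$, the right hand side of \eqref{Eqn:Rec} is $\partial_sU\cdot\nabla\varphi$. Let $\hat A$ and $\hat B$ be the coefficients of $A^{(d-2)}$ and $B^{(d-3)}$ at the frequency $\mu\nu+b$, where $b\neq0$. They satisfy
\[
	\mu\hat A+(b\cdot q)\hat B=0,\qquad
	(b\cdot q)\hat A-\mu|q|^2\hat B=\hat V_{\mu\nu+b}\;b\cdot\nabla\varphi .
\]
Hence
\[
	\hat B=-\frac{\mu\,\hat V_{\mu\nu+b}\;b\cdot\nabla\varphi}{(b\cdot q)^2+\mu^2|q|^2}.
\]
Let $b\in E\cap\nu^\perp$ be non-zero. Then only finitely many $\mu$ contribute, and $b\cdot\nabla\varphi\not\equiv0$ by Lemma \ref{Lem:Oblique}(b). So \eqref{Eqn:Bwall} gives
\[
	\sum_\mu\frac{\mu\,\hat V_{\mu\nu+b}\,e^{i\mu t_0}}{(b\cdot q)^2+\mu^2|q|^2}=0 .
\]
Since $\dim\nu^\perp\ge2$, the function $(b\cdot q)^2/|q|^2$ is not constant. Terms with different values of $\mu^2$ are therefore linearly independent, and
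\begin{equation}\label{Eqn:Mirror}
	\hat V_{\mu\nu+b}\,e^{i\mu t_0}=\hat V_{-\mu\nu+b}\,e^{-i\mu t_0}\qquad\text{for all }\mu .
\end{equation}
In other words, $U_{[b]}$ is even about $t_0$.

Put $y=\im t_0\neq0$. Take absolute values in \eqref{Eqn:Mirror} for $(\mu,b)$ and for $(-\mu,-b)$. Since $V$ is real, $|\hat V_{-m}|=|\hat V_m|$, and we obtain
\[
	|\hat V_{\mu\nu+b}|=e^{2\mu y}|\hat V_{-\mu\nu+b}|,\qquad
	|\hat V_{\mu\nu+b}|=e^{-2\mu y}|\hat V_{-\mu\nu+b}| .
\]
So $\hat V_{\mu\nu+b}=0$ whenever $\mu\neq0$. This contradicts Lemma \ref{Lem:Oblique}(a).
\end{proof}

\section{Entire Potentials}\label{Sec:Entire}

\begin{proposition}\label{Prp:Entire}
Under assumption \eqref{Eqn:Hyp}, the functions $v_j$ are not all entire.
\end{proposition}

Suppose that they are. In place of a pole, we use a point far from the real torus at which one of them is largest. From now on $r$ is a parameter which tends to infinity.

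\subsection{The Dominant Direction}

We use the following form of the Wiman--Valiron theorem \cite{Hayman}. It is elementary when $f$ is a polynomial.

\begin{previousresult}
Let $f$ be a non-constant entire function. Let $z_R$ be a point of maximum modulus on $|z|=R$, and let $N(R)$ be the index of the largest term of the Taylor series of $f$ on this circle. As $R\to\infty$ outside a set of finite logarithmic measure,
\[
	f(z_Re^{\theta/N(R)})/f(z_R)\to e^\theta
\]
locally uniformly in $\theta\in\C$.
\end{previousresult}

Let $v_j^+$ be the part of $v_j$ with positive frequencies. It is a non-constant entire function of $e^{i\omega_jt}$. Put
\[
	M=M(r)=\max_j\max_{\im t=-r}|v_j^+(t)| .
\]
By Borel's growth lemma, $M(r+\log^{-2}M)\le eM$ outside a set of finite measure. Let $r\to\infty$ along a sequence which avoids this set and the Wiman--Valiron exceptional sets. We pass to subsequences freely. After renumbering, the maximum is attained by $v_1^+$, at a point $t_r$.

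Use the notation of Section \ref{Sec:Split} with $\nu=\nu_1$. Cauchy's estimates and the reality of $V$ give
\begin{equation}\label{Eqn:Cauchy}
	|\hat V_m|e^{r|m|}\le M\min\bigl(1,\,e^{1-|m|/\log^2M}\bigr),\qquad m\in\cS\cap E .
\end{equation}
Let $\alpha$ be the frequency of the largest term of $v_1^+$ on $\im t=-r$. By \eqref{Eqn:Cauchy}, $\omega_1\le\alpha\le C\log^3M$. The function $v-v_1^+$ is bounded in the lower half plane, so
\begin{equation}\label{Eqn:WV}
	v(t_r-i\theta/\alpha)/v_1^+(t_r)\to e^\theta
\end{equation}
locally uniformly in $\theta$.

The size of the remaining part $U$ is measured by
\[
	u=\max_{m\in\cS\setminus\R\nu}|\hat V_m|e^{r\,m\cdot\nu}.
\]
By Lemma \ref{Lem:Oblique}(a) and the symmetry $\cS=-\cS$, we have $u\to\infty$. Let $\kappa=\max_{j\ne1}|\nu_j\cdot\nu|$ and $\delta=1-\kappa>0$. For $m\in\cS\cap E$, \eqref{Eqn:Cauchy} gives $|\hat V_m|e^{\kappa r|m|}\le|\hat V_m|^{\delta}M^\kappa$. Frequencies in the other blocks are orthogonal to $\nu$. Hence
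\begin{equation}\label{Eqn:Small}
	u\le CM^{1-\delta}.
\end{equation}

For large $r$, the maximum defining $u$ is attained at a frequency $\mu\nu+b\in E$ with $\mu>0$ and $b\ne0$. We fix this $b$, which depends on $r$. By \eqref{Eqn:Cauchy},
\[
	c\le|b|\le C\log^3M .
\]
There are only finitely many possibilities for $\xi=b/|b|$, so we may assume that $\xi$ is independent of $r$.

\subsection{Estimates for the Integral}

Put
\[
	\|f\|_K=\sum_m(1+|m|)^K|\hat f_m|e^{r\,m\cdot\nu}.
\]
These norms are submultiplicative, and they bound $|f|$ on $\im t=-r$. For a polynomial $f=\sum f_Ip^I$, we write $f=\OO(X)$ if for all $K$ and all $\epsilon>0$ there is a constant $C$ such that
\[
	\|f_I\|_K\le CXM^{\epsilon-|I|/2}
\]
for all $I$, along our sequence. Thus a momentum counts as $M^{1/2}$, while derivatives in $x$ and powers of $\log M$ cost nothing. For functions of $t$ alone we use the same notation, with $\nu\cdot m$ replaced by the frequency in $t$.

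By \eqref{Eqn:Cauchy}, $v=\OO(M)$. Also $U=\OO(u)$. Indeed, the frequencies with $|m|\le\log^4M$ contribute at most $u$ times a power of $\log M$. The others contribute a bounded amount, by \eqref{Eqn:Cauchy} and the smoothness of $V$.

\begin{lemma}\label{Lem:Est}
We have $B^{(d-1)}=0$. With $\varphi(q)=A^{(d)}$,
\[
	A=\varphi+\OO(M^{d/2-\delta}),\qquad B=\OO(M^{(d-1)/2-\delta}).
\]
\end{lemma}

\begin{proof}
Write $F=A+\rho B$. The mean values of its coefficients do not depend on $r$. So Lemma \ref{Lem:D}(a) and \eqref{Eqn:Rec} give $F=\OO(M^{d/2})$, by downward induction on the degree. In the part of \eqref{Eqn:Rec} with non-zero frequency in $s$, every term on the right contains $U$ or a coefficient of $F-F_{[0]}$. The same induction and \eqref{Eqn:Small} therefore give
\[
	F-F_{[0]}=\OO(uM^{d/2-1})=\OO(M^{d/2-\delta}).
\]
It remains to treat $F_{[0]}$. Averaging \eqref{Eqn:E1} and \eqref{Eqn:E2} over $s$ gives
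\begin{equation}\label{Eqn:Avg}
	\partial_tA_{[0]}=\OO(M^{d/2-\delta}),\qquad
	(|q|^2+2v)\partial_tB_{[0]}+v'B_{[0]}=\OO(M^{(d+1)/2-\delta}).
\end{equation}
The first estimate proves the claim for $A$.

For $B$ we follow the proof of Lemma \ref{Lem:Refl}. The $t$-derivative of $(|q|^2+2v)B_{[0]}^2$ is $\OO(M^{d-\delta})$. Its mean value is a fixed polynomial in $q$, so
\[
	(|q|^2+2v)B_{[0]}^2=|q|^2\bigl(B^{(d-1)}\bigr)^2+\OO(M^{d-\delta}).
\]
Evaluate this at $t=t_r$ and $q=\sqrt{-2v(t_r)}\,e$, where $e$ is a real unit vector in $\nu^\perp$. The left hand side vanishes, and $|v(t_r)|/M\to1$. Hence $B^{(d-1)}(e)=0$ for every $e$.

The second estimate in \eqref{Eqn:Avg} now bounds $|q|^2\partial_tB_{[0]}^{(j-2)}$ in terms of $B_{[0]}^{(j)}$. Downward induction on $j$ proves the claim for $B$.
\end{proof}

\begin{lemma}\label{Lem:ODE}
There is an integer $l\ge1$, independent of $r$, such that
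\[
	(2v\partial_t^2+v'\partial_t)^lU_{[b]}=\OO(uM^{l-\delta}).
\]
\end{lemma}

\begin{proof}
Take the components of \eqref{Eqn:E1} and \eqref{Eqn:E2} with frequency $b$ in $s$. By Lemma \ref{Lem:Est},
\begin{align*}
	\partial_tA_{[b]}+i(b\cdot q)B_{[b]}&=\OO(uM^{(d-2)/2-\delta}),\\
	i(b\cdot q)A_{[b]}-\bigl((|q|^2+2v)\partial_t+v'\bigr)B_{[b]}&=i(b\cdot\nabla\varphi)U_{[b]}+\OO(uM^{(d-1)/2-\delta}).
\end{align*}
Put $\zeta=\xi\cdot q$, $\eta=|q|^2$ and $\cP=(\eta+2v)\partial_t^2+v'\partial_t$. Eliminating $B_{[b]}$ gives
\begin{equation}\label{Eqn:Lin}
	(\cP-|b|^2\zeta^2)A_{[b]}=-|b|^2\,\zeta\,(\xi\cdot\nabla\varphi)\,U_{[b]}+\OO(uM^{d/2-\delta}).
\end{equation}

Let $q'$ be the component of $q$ orthogonal to $\xi$. It has $n-2\ge1$ entries. So $\C[q]$ is a free module over the polynomial ring $\C[\zeta^2,\eta]=\C[\zeta^2,|q'|^2]$. A basis is given by the elements $Y(q')$ and $\zeta Y(q')$, where $Y$ runs over a basis of homogeneous harmonic polynomials.

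By Lemma \ref{Lem:Oblique}(b), the polynomial $\zeta\,(\xi\cdot\nabla\varphi)$ has a non-zero coefficient
\[
	\sum_{j=0}^{l}\chi_j\zeta^{2j}\eta^{e-j},\qquad \chi_l\neq0,
\]
at some basis element, of degree $d-2e$. Take this coefficient of \eqref{Eqn:Lin}, and apply the linear map
\[
	\sum_j\zeta^{2j}f_j(t,\eta)\longmapsto\sum_j|b|^{-2j}\cP^jf_j(t,\eta).
\]
This map annihilates the left hand side. It preserves the error estimate, since $\cP$ and $\zeta^2$ both count as $M$. Hence
\[
	\sum_{j=0}^l\chi_j|b|^{-2j}\eta^{e-j}\cP^jU_{[b]}=\OO(uM^{e-\delta}).
\]
The coefficient of $\eta^{e-l}$ gives the required estimate. If $l=0$, apply $2v\partial_t^2+v'\partial_t$ once more.
\end{proof}

\subsection{Passage to the Limit}

\begin{proof}[Proof of Proposition \ref{Prp:Entire}]
Let $\beta=\max(\alpha,|b|)$, and substitute $t=t_r-i\theta/\beta$. We may assume that
\[
	\alpha/\beta\to\sigma,\qquad \varepsilon:=|b|/\beta\to\varepsilon_0,\qquad\text{where }\max(\sigma,\varepsilon_0)=1 .
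\]
By \eqref{Eqn:WV}, the function $\tilde v(\theta)=v/v_1^+(t_r)$ converges to $e^{\sigma\theta}$ locally uniformly.

Among the lines $\R\nu_j$, those which can contribute to $U_{[b]}$ are spanned by vectors $c_j\nu+\xi$. The real numbers $c_j$ are distinct and independent of $r$. Thus
\[
	U_{[b]}=\sum_j\gamma_je^{\varepsilon c_j\theta},\qquad |\gamma_j|\le u .
\]
Equality holds for some $j$ with $c_j>0$, and $\gamma_j$ stays bounded when $c_j\le0$.

Let $J'$ be the number of non-zero $c_j$, and put
\[
	u_*=\max_{1\le i\le J'}\bigl|\partial_\theta^iU_{[b]}|_{\theta=0}\bigr|,\qquad y=\partial_\theta U_{[b]}/u_* .
\]
Inverting a Vandermonde matrix gives $u_*\ge c\,u\,\varepsilon^{J'}$. Also $\varepsilon\ge c\log^{-3}M$.

The function $y$ solves $\prod_{c_j\neq0}(\partial_\theta-\varepsilon c_j)y=0$, with initial data of maximum norm one. So a subsequence converges locally uniformly to a non-zero solution $y_\infty$ of the limiting equation. If $\varepsilon_0=0$, then $y_\infty$ is a polynomial. If $\varepsilon_0>0$, then $u_*\ge cu\to\infty$, and $y_\infty$ is a linear combination of the exponentials $e^{\varepsilon_0c_j\theta}$ with $c_j>0$.

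For imaginary $\theta$ we have $\im t=-r$. There, Lemma \ref{Lem:ODE} and the lower bound for $u_*$ give
\[
	(2\tilde v\partial_\theta^2+\tilde v'\partial_\theta)^l\,U_{[b]}/u_*\to0 .
\]
The operator converges to
\[
	2^l(e^{\sigma\theta/2}\partial_\theta)^{2l}=2^le^{l\sigma\theta}\prod_{i=0}^{2l-1}(\partial_\theta+i\sigma/2),
\]
where $i$ is an integer index. Therefore
\[
	\prod_{i=1}^{2l-1}(\partial_\theta+i\sigma/2)\,y_\infty=0 .
\]
If $\varepsilon_0=0$, then $\sigma=1$ and this operator is injective on polynomials. If $\varepsilon_0>0$, it is injective on sums of exponentials with positive exponents. In both cases $y_\infty=0$, which is a contradiction.
\end{proof}

\section{Classification of Integrals}\label{Sec:Class}

In polynomials in the $H_i$ and $p_0$, we give each $H_i$ degree two and each component of $p_0$ degree one.

\begin{theorem}\label{Thm:Level}
Let $n\ge3$ and $V<0$. The symbol of every integral on $\Sigma$ is invariant under $O(E_1)\times\dots\times O(E_h)$. An integral of degree $d$ agrees on $\Sigma$ with a polynomial of degree at most $d$ in $H_1,\dots,H_h$ and $p_0$.
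\end{theorem}

\begin{proof}
We use induction on $d$. An integral of degree zero is constant. Let $F$ have degree $d\ge1$ and symbol $\Phi$. As before, we may assume that $F$ has the parity of $d$.

Let $E$ be a block with $\dim E\ge2$. Propositions \ref{Prp:Cont}, \ref{Prp:Poles} and \ref{Prp:Entire} show that \eqref{Eqn:Hyp} is impossible. So $\Phi$ is invariant under $SO(E)$, and hence under $O(E)$.

Let $E=\R\nu$ be a block of dimension one, and use the notation of Section \ref{Sec:Split}. Then $V=v(t)+U(s)$ with $v$ non-constant. The vector field $\mathcal{X}=\rho\partial_t-v'\partial_\rho$ commutes with $\cL$, and annihilates $H$, all $H_i$ and $p_0$. Since $\Phi$ is constant, $\mathcal{X}F$ is an integral of degree less than $d$. By induction, $\mathcal{X}^2F=0$ on $\Sigma$. As $F$ is bounded on the compact manifold $\Sigma$, it follows that $\mathcal{X}F=0$. The even part of this equation is
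\[
	(|q|^2+2V)\partial_tB+v'B=0 .
\]
Lemma \ref{Lem:Refl}, applied for each $s$, gives $B=0$. So $\Phi$ is invariant under $O(E)$ in this case too.

It follows that $\Phi=P(|p_1|^2,\dots,|p_h|^2,p_0)$ for some polynomial $P$. The integral $F-P(2H_1,\dots,2H_h,p_0)$ has degree less than $d$, and the induction is complete.
\end{proof}

\begin{theorem}\label{Thm:Killing}
Let $n\ge3$ and $g=\lambda g_0$. The Killing tensors of $g$ are generated by $H_g$, $K_1,\dots,K_h$ and the components of $p_0$. The metric $g$ is a Killing scale for $\Phi$ if and only if $\Phi$ is invariant under $O(E_1)\times\dots\times O(E_h)$.
\end{theorem}

\begin{proof}
Put $V=-\lambda/2$, so that $\Sigma=\{H_g=1\}$. A homogeneous polynomial is a Killing tensor of $g$ if and only if it is an integral on $\Sigma$. In particular $K_i$, which equals $2H_i$ on $\Sigma$, is a Killing tensor.

By Theorem \ref{Thm:Level}, a Killing tensor of rank $\ell$ agrees on $\Sigma$ with a polynomial of degree at most $\ell$ in the $K_i$ and $p_0$. We may take this polynomial to have the parity of $\ell$. Multiplying its terms by powers of $H_g$ makes it homogeneous of degree $\ell$, and then the two agree everywhere.

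If the trace-free part of a Killing tensor is non-zero, it is the symbol. So it is invariant by Theorem \ref{Thm:Level}. Conversely, if $\Phi=P(|p_1|^2,\dots,|p_h|^2,p_0)$, then $P(K_1,\dots,K_h,p_0)$ is a Killing tensor with trace-free part $\Phi$.
\end{proof}

\begin{theorem}\label{Thm:Natural}
Let $V$ be a smooth real function on a flat torus of dimension $n\ge1$. Every polynomial integral of $H$ is a polynomial in $H_1,\dots,H_h$ and the components of $p_0$.
\end{theorem}

\begin{proof}
Choose a constant $c>\max V$. Take the product of $T$ with a flat two-torus, with momenta $p'$, and consider $H+\frac12|p'|^2-c$ on it. The potential $V-c$ has the same blocks as $V$, and a polynomial integral $F$ of $H$ is an integral on the zero level of the new Hamiltonian.

By Theorem \ref{Thm:Level}, $F$ agrees on this level with a polynomial in the $H_i$, $p_0$ and $p'$. Averaging over rotations of $p'$, we may assume that $p'$ enters only through
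\[
	|p'|^2=2c-2H=2c-2\hat V_0-|p_0|^2-2\sum_iH_i .
\]
So $F$ agrees with a polynomial in the $H_i$ and $p_0$ on $\{H<c\}$. This set meets every fibre in a non-empty open set, so the two agree everywhere.
\end{proof}

\begin{corollary}\label{Cor:Conj}
The maximal number of independent polynomial integrals of $H$ is $h+\dim E_0$. It equals $n$ if and only if $\cS$ lies on mutually orthogonal lines through the origin. If $n=2$ and $V$ is not constant, exactly one of the following holds.
\begin{enumerate}
\item[(a)] Every integral is a polynomial in $H$.
\item[(b)] The potential depends on one linear coordinate, and the integrals are generated by $H$ and a linear integral.
\item[(c)] The potential is a sum of non-constant functions of two orthogonal linear coordinates. The integrals are generated by two quadratic integrals, and all have even degree.
\end{enumerate}
\end{corollary}

\begin{proof}
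The generators in Theorem \ref{Thm:Natural} are functionally independent. Their number is $h+\dim E_0$, and this equals $n$ exactly when every block is a line. For $n=2$, the three cases are one block of dimension two, one block of dimension one, and two blocks.
\end{proof}

In case (b), the square of the linear integral is a quadratic integral independent of $H$. So Corollary \ref{Cor:Conj} contains Theorem \ref{Thm:B}.

\section{Examples}\label{Sec:Ex}

Let $f_1,f_2,f_3$ be non-constant smooth real $2\pi$-periodic functions, and let
\[
	V=f_1(x_1)+f_2(x_2)+f_3(x_1+x_2)
\]
on $\R^2/2\pi\Z^2$. There is a single block, of dimension two. So every polynomial integral is a polynomial in $H$, however the $f_i$ are chosen. For $c>\max V$, the Killing tensors of the metric $(c-V)(dx_1^2+dx_2^2+dx_3^2)$ on the three-torus are generated by the metric and the Killing field $\partial/\partial x_3$.

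Both the reality and the regularity of $V$ are needed. On $\R^3/2\pi\Z^3$, let
\[
	V=f(x_1-x_2)+f(x_2-x_3)+f(x_3-x_1),
\]
and consider
\[
	F=p_1p_2p_3-p_1f(x_2-x_3)-p_2f(x_3-x_1)-p_3f(x_1-x_2),
\]
where $p_1,p_2,p_3$ now denote the coordinate momenta. This is an integral for the complex Toda potential $f(t)=e^{it}$, and for the singular Calogero--Sutherland potential $f(t)=\sin^{-2}t$. Its leading term is invariant under the reflections in the three directions on which $V$ depends, but not under the rotations of the plane that they span.

In the first example the spectrum is not symmetric, and no two of its points make an acute angle. So the frequency used in Section \ref{Sec:Entire} does not exist. In the second example the potential is even about its poles, as in \eqref{Eqn:Mirror}. However, the poles are real, so the last step of Section \ref{Sec:Poles} gives no contradiction.

\end{document}
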